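\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\textnormal{Tr}}
\newcommand{\diag}{\textnormal{diag}}
\newcommand{\lcm}{\textnormal{lcm}}

\begin{document}

\title{Perfect single-error-correcting codes in Johnson graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delsarte conjectured in 1973 that the Johnson graphs contain no
non-trivial perfect codes. We prove this for codes of radius $1$:
if $2\leq w\leq n-2$, then $J(n,w)$ has a perfect
single-error-correcting code only for $(n,w)=(6,3)$.
A non-trivial code would force several prime powers to lie very close
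to a power of $2$. An interpolation determinant shows that their
exponents are at most $106$, and the remaining exponents are excluded
with known bounds for squares and cubes.
\end{abstract}

\maketitle

\section{Introduction}

Which finite metric spaces can be tiled by balls of one fixed radius
is among the oldest questions of coding theory. The centers of such a
tiling form a \emph{perfect code}. For Hamming spaces over finite
fields the parameters of all perfect codes have been known since 1973
\cite{Tietavainen}. In the same year Delsarte \cite{Delsarte} asked
the question for binary words of length $n$ and constant weight $w$,
that is, for the Johnson graph $J(n,w)$. Here the only obvious
examples are the whole space, a single word, and two complementary
words when $n=2w$ and $w$ is odd. Delsarte's conjecture says that there
are no others.

Bannai \cite{Bannai} and Hammond \cite{Hammond} excluded the graphs
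with $|n-2w|=1$ and $|n-2w|=2$, and Roos \cite{Roos} bounded $n$ in
terms of $w$ and the radius. Etzion \cite{Etzion} obtained congruence
conditions from the Steiner systems inside a perfect code. Etzion and
Schwartz \cite{EtzionSchwartz} excluded the radii $3$, $7$ and $8$,
and also radius $1$ for $n\leq 50000$. The work closest to ours is
that of Gordon \cite{Gordon}. He found that a perfect code of radius
$1$ forces several perfect powers into an interval that is shorter
than the square root of its endpoints. A computer search for such
powers then gave $n>2^{250}$.

The present paper settles Delsarte's conjecture for radius $1$, for
all $n$ and $w$ (Theorem \ref{main}). Codes of larger radius are not
treated. Section \ref{johnson} fixes the notation and states the
published results that are used. Two of them, due to Gordon and to
de Weger, rest on computer calculations. No further machine
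computation is needed. For distance-regular graphs we refer to
\cite{BCN}, and for the history of the problem to \cite{EtzionBook}.

The main invariant of a putative code is its set of \emph{exponents},
the exponents of the prime powers in Gordon's interval (Section
\ref{exponents}). Their reciprocals sum to almost $1$, and their
product bounds the length of the interval. The interval is therefore
much shorter than it appears at first, and it contains a power of $2$.

The central step is Theorem \ref{powers}, a lower bound for
$|2^k-p^l|$ that holds as soon as $l\geq 107$. Its proof follows
Laurent's method of interpolation determinants
\cite{Laurent1,LMN,Laurent2}, with the usual Schwarz lemma replaced by
the Harish-Chandra--Itzykson--Zuber integral. The small threshold is
essential: the reciprocals of the primes from $5$ to $103$ sum to
just under $0.99$, whereas the reciprocals of the exponents sum to
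more than $0.99$. Section \ref{final} draws the conclusion.

\section{Johnson graphs}\label{johnson}

The vertices of $J(n,w)$ are the $w$-element subsets of an
$n$-element set, and the distance of $X$ and $Y$ is $|X\setminus Y|$.
A set $C$ of vertices is a \emph{perfect code of radius $1$} if every
vertex has distance at most $1$ from exactly one element of $C$.
Put $w':=n-w$. Taking complements identifies $J(n,w)$ with $J(n,w')$,
and $J(n,1)$ is a complete graph. So throughout we assume
$$2\leq w\leq w'.$$
A ball of radius $1$ has $\Phi:=1+ww'$ elements.

The eigenvalues of the adjacency matrix $A$ of $J(n,w)$ are the
distinct numbers
$$\theta_i=(w-i)(w'-i)-i=ww'-i(n+1-i)\qquad (0\leq i\leq w).$$
If $V_i$ is the eigenspace of $\theta_i$, then
$V_0\oplus\cdots\oplus V_t$ is spanned by the functions of $X$ that
depend only on the intersection of $X$ with some $t$-element set
(see \cite{Delsarte} and \cite[Section 9.1]{BCN}).

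\subsection{The parameters of a perfect code}

The next two lemmas are well known (see
\cite{Martin,Etzion,EtzionSchwartz}). We include the short proofs.

\begin{lemma}\label{param}
Assume that $J(n,w)$ has a perfect code of radius $1$. Then there are
integers $1\leq a\leq b$ such that, with
$$j:=ab+1\quad\mbox{and}\quad m:=j+a+b+1=(a+1)(b+1)+1,$$
we have $w=j+a$, $w'=j+b$ and $\Phi=jm$. Moreover $\Phi$ divides
$\binom{m}{i}$ for all $a<i<m-a$.
\end{lemma}

\begin{proof}
The characteristic function $f$ of the code satisfies $(A+I)f=1$.
So $f-1/\Phi$ is an eigenvector of $A$ with eigenvalue $-1$, and
$\theta_j=-1$ for some $1\leq j\leq w$. Put $a:=w-j$ and $b:=w'-j$.
The two expressions for $\theta_j$ give $j=ab+1$ and
$\Phi=j(n+1-j)=jm$. If $a=0$ then $w=j=1$, so $a\geq 1$.

Fix a set $S$ of $j-1$ points and a subset $T\subseteq S$. As
$f-1/\Phi\in V_j$, the code contains the fraction $1/\Phi$ of the
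$\binom{m}{w-|T|}$ vertices $X$ with $X\cap S=T$. Hence $\Phi$ divides
$\binom{m}{i}$ for $a+1\leq i\leq w=m-b-1$, and by symmetry also for
$b+1\leq i\leq m-a-1$. Since $m>2b$, these two ranges cover all
$a<i<m-a$.
\end{proof}

\begin{lemma}\label{even}
If $J(n,w)$ has a perfect code of radius $1$, then $\Phi$ is even.
\end{lemma}

\begin{proof}
Distinct codewords have distance at least $3$. Fix a codeword $X$ and
two points $u,u'\notin X$. For every pair $P\subseteq X$ the vertex
$(X\setminus P)\cup\{u,u'\}$ is adjacent to exactly one codeword. This
is the unique codeword $Y$ at distance $3$ from $X$ with $u,u'\in Y$
and $P\subseteq X\setminus Y$. So these sets $X\setminus Y$ form a
Steiner triple system on $X$, and $w$ is odd. Taking complements shows
that $w'$ is odd as well.
\end{proof}

\subsection{The known bounds}

\begin{theorem}[\cite{Gordon}]\label{gordon}
If $J(n,w)$ has a perfect code of radius $1$ and $(n,w)\neq(6,3)$,
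then $n>2^{250}$.
\end{theorem}

We also use the following results from number theory. Here and below
$\log$ is the natural logarithm.

\begin{theorem}\label{known}
\begin{itemize}
\item[(a)] \textnormal{(de Weger \cite{deWeger})}
Let $p<200$ be an odd prime, $l\geq 2$ and $k\geq 249$. Then
$|2^k-p^l|\geq\min(2^k,p^l)^{1/2}$.
\item[(b)] \textnormal{(Bauer and Bennett \cite{BauerBennett})}
Let $k>15$ be odd and $y\in\Z$. Then $|2^k-y^2|>2^{0.26k}$.
\item[(c)] \textnormal{(Bennett \cite{Bennett})}
For all positive integers $u,v$ we have
$|\sqrt[3]{2}-u/v|>\frac14 v^{-2.45}$.
\item[(d)] \textnormal{(Rosser and Schoenfeld \cite{RS})}
For all positive integers $x$ we have
$\log\lcm(1,\ldots,x)<1.03883\,x$.
\end{itemize}
\end{theorem}

Part (a) is contained in de Weger's complete solution of the
inequality $|p_1^{x_1}-p_2^{x_2}|<\min(p_1^{x_1},p_2^{x_2})^{1/2}$ for
primes $p_1<p_2<200$ and exponents $x_1,x_2\geq 2$.

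\section{The exponents of a perfect code}\label{exponents}

In this section $J(n,w)\neq J(6,3)$ is a Johnson graph with a perfect
code of radius $1$, and $a,b,j,m$ are as in Lemma \ref{param}. Note
that
\begin{equation}\label{size}
m-a=ab+b+2>\max(a^2,\ j,\ m/2).
\end{equation}
For a prime $p$ let $l(p)$ be the largest integer with
$p^{l(p)}\leq m$.

\subsection{Prime powers in a short interval}

The following proposition is essentially due to Gordon \cite{Gordon},
who also considered the sum of the reciprocals of the $l(p)$.

\begin{proposition}\label{window}
\begin{itemize}
\item[(a)] If the prime $p$ divides $\Phi$, then
$m-a\leq p^{l(p)}\leq m$.
\item[(b)] $\Phi$ is square-free.
\item[(c)] If $p$ and $p'$ are distinct prime divisors of $\Phi$, then
$l(p)$ and $l(p')$ are coprime.
\end{itemize}
\end{proposition}

\begin{proof}
Put $l:=l(p)$ and $q:=p^l$. As $p$ divides $jm$ we have $p\leq m$, so
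$l\geq 1$.

(a) By the theorem of Lucas, $\binom{m}{q}$ is not divisible by $p$.
So Lemma \ref{param} gives $q\leq a$ or $q\geq m-a$. In the first case
$m<pq\leq a^2$, contradicting \eqref{size}.

(b) If $l=1$, then $p\geq m-a$, so $p=m>j$ by \eqref{size} and $p^2$
does not divide $\Phi$. Let $l\geq 2$ and $i:=p^{l-1}$. Then
$a<\sqrt q\leq i\leq m/2<m-a$, so $\Phi$ divides $\binom{m}{i}$. We
have $m-i=(p-1)p^{l-1}+r$ with $0\leq r\leq a<p^{l-1}$. Adding $i$ to
this number in base $p$ produces exactly one carry. By Kummer's
theorem $p^2$ does not divide $\binom{m}{i}$.

(c) For $g\geq 2$ two distinct $g$-th powers that are at least $m-a$
differ by at least $2\sqrt{m-a}>a$. So the interval in (a) contains at
most one $g$-th power.
\end{proof}

Put $k:=l(2)$. As $n=j+m-1<2m$, Theorem \ref{gordon} gives
$$k\geq 249 .$$
By Lemma \ref{even} the power $2^k$ lies in the interval $[m-a,m]$.
Since $j$ is square-free we may write
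$$j=2^{\iota}p_1\cdots p_r$$
with $\iota\in\{0,1\}$ and distinct odd primes $p_i$. Here $r\geq 1$,
because $j\leq 2$ would mean $a=b=1$ and $(n,w)=(6,3)$.

\begin{definition}
The numbers $l_i:=l(p_i)$, $1\leq i\leq r$, are called the
\emph{exponents} of the code. We put
$$K:=l_1\cdots l_r\quad\mbox{and}\quad
\sigma:=\frac1{l_1}+\cdots+\frac1{l_r}.$$
\end{definition}

As $p_i\leq j<m-a$, all exponents are at least $2$. By Proposition
\ref{window} the numbers $k,l_1,\ldots,l_r$ are pairwise coprime and
\begin{equation}\label{close}
|2^k-p_i^{l_i}|\leq a<\min(2^k,p_i^{l_i})^{1/2},\qquad
p_i^{l_i}>2^{k-1}.
\end{equation}

\subsection{The length of the interval}

\begin{proposition}\label{short}
\begin{itemize}
\item[(a)] $p_i\geq 211$ and $7.72\,l_i\leq k$ for all $i$.
\item[(b)] $a<1.45\,K<2^{0.197k}$.
\item[(c)] $\sigma>0.99$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{close} and Theorem \ref{known} (a) we have $p_i>200$, hence
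$p_i\geq 211>2^{7.721}$. Also $p_i^{l_i}\leq 2^k+a<2^{k+0.001}$. This
proves (a). As the exponents are pairwise coprime, $K$ divides the
least common multiple of the positive integers up to $k/7.72$. So
Theorem \ref{known} (d) gives
\begin{equation}\label{Kbound}
K<2^{0.1942k}.
\end{equation}

Consider the rational number $D:=k-\iota-k\sigma$. Since
$k,l_1,\ldots,l_r$ are pairwise coprime, its denominator is exactly
$K>1$. In particular $|D|\geq 1/K$. Write
$l_i\log_2p_i=k+\eta_i$. Then
$$|\eta_i|\leq\log_2\frac{m}{m-a}\leq\log_2\Big(1+\frac1b\Big)
\quad\mbox{and}\quad
D=(k-\log_2j)+\sum_{i=1}^r\frac{\eta_i}{l_i}.$$
We have $\sigma<1$, because
$\sigma\log(m-a)\leq\sum_i\log p_i\leq\log j<\log(m-a)$. Moreover
$$0<k-\log_2j\leq\log_2\frac mj
\leq\log_2\Big(1+\frac1a\Big)+\log_2\Big(1+\frac1b\Big).$$
Together this yields
\begin{equation}\label{Dbound}
\frac1K\leq|D|\leq\frac1{\log 2}\Big(\frac1a+\frac2b\Big).
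\end{equation}
As $a\leq b$ we first get $a\leq 3K/\log 2<2^{0.21k}$. Now
$(a+1)(b+1)=m-1\geq 2^k-1$ shows that $2a/b<0.001$, so \eqref{Dbound}
improves to $1/K\leq|D|<1.45/a$. With \eqref{Kbound} and $k\geq 249$
we obtain (b). Finally
$$\sigma=1-\frac{\iota+D}{k}>1-\frac{2.45}{249}>0.99 .\qedhere$$
\end{proof}

\section{Powers close to a power of 2}\label{transc}

This section is independent of the previous ones. Its aim is the
following estimate.

\begin{theorem}\label{powers}
Let $p\geq 211$ and $l\geq 107$ be integers and let $k$ be a positive
integer prime to $l$. Then $|2^k-p^l|>p^{l/5}$.
\end{theorem}

For the rest of the section we assume that $|2^k-p^l|\leq p^{l/5}$.
Put
$$E:=0.795\,l\log p\geq 4.25\,l\quad\mbox{and}\quad
\varepsilon:=\exp(-E).$$
Since $|2^k/p^l-1|\leq p^{-0.8l}$ and $p^{0.005l}>2$, we have
\begin{equation}\label{eps}
2^{k/l}\leq p^{1.001}\quad\mbox{and}\quad
|(2^k/p^l)^{\tau}-1|\leq\varepsilon\ \mbox{ for all }\ -1\leq\tau\leq 1 .
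\end{equation}
We choose the parameters
$$s:=\Big\lfloor\frac{\sqrt l}{2}\Big\rfloor,\quad h:=\log(4s),\quad
t:=\Big\lfloor\frac{E}{3hs}\Big\rfloor,\quad
R:=t+2,\quad d:=st,\quad N:=3d .$$
Then $s\geq 5$ and $3s\leq l$. Moreover $t\geq 10$. For $s=5$ this
follows from $4.25\cdot 107>150\log 20$, and for $s\geq 6$ from
$E\geq 17s^2>30s\log(4s)$.

\subsection{A non-zero determinant}

For every integer $0\leq v<3s$ there are exactly $R$ numbers
$x\in vk/l+\Z$ with $-R/2\leq x<R/2$. To each of them we attach the
rational number
$$y:=p^v\,2^{x-vk/l}=2^x(p^l/2^k)^{v/l}.$$
Let $\mathcal P$ be the set of the $3sR$ points $(x,y)$ so obtained.
As $k$ is prime to $l$ and $3s\leq l$, their first coordinates are
pairwise distinct, and $lx\in\Z$. Consider the $N$ functions
$$\binom{lx}{i}\,y^{\mu}\qquad(0\leq i<d,\ \mu\in\{-1,0,1\}).$$
The next lemma is the standard zero estimate of \cite{LMN} in our
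situation.

\begin{lemma}\label{zero}
These $N$ functions are linearly independent on $\mathcal P$.
\end{lemma}

\begin{proof}
Otherwise there are a non-empty set $M\subseteq\{-1,0,1\}$ and
non-zero polynomials $P_\mu$ of degree less than $d$ such that
$\sum_{\mu\in M}P_\mu(x)y^\mu=0$ on $\mathcal P$. There are $3st=N$
points $(x,y)\in\mathcal P$ with $x<R/2-2$. For these,
$(x+u,2^uy)\in\mathcal P$ for $u=0,1,2$. So their first coordinates
are roots of the polynomial
$$\det\big(2^{u\mu}P_\mu(X+u)\big)_{0\leq u<|M|,\ \mu\in M}.$$
This polynomial has degree less than $N$. Its leading coefficient is
the product of those of the $P_\mu$ and a non-zero Vandermonde
determinant, a contradiction.
\end{proof}

So we may choose $N$ points of $\mathcal P$ such that the $N\times N$
matrix with rows indexed by these points, columns indexed by the pairs
$(i,\mu)$ and entries $\binom{lx}{i}y^\mu$ has determinant
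$\Delta\neq 0$.

\subsection{The lower bound}

\begin{lemma}\label{lower}
$\log|\Delta|\geq-2.001\cdot\frac{13}{6}\,ds\log p-dR\log 2$.
\end{lemma}

\begin{proof}
Every term in the expansion of $\Delta$ is an integer multiple of
$\prod_{I}y\prod_{I'}y^{-1}$, where $I$ and $I'$ are sets of $d$
points of $\mathcal P$. This product equals $p^f2^g$ with the integers
$$f=\sum_Iv-\sum_{I'}v\quad\mbox{and}\quad
g=\sum_Ix-\sum_{I'}x-\frac{fk}{l}.$$
Each value of $v$ occurs $R$ times in $\mathcal P$. So the sum of $v$
over $d$ points is at least
$$\sum_{i=0}^{d-1}\Big\lfloor\frac iR\Big\rfloor
\geq\frac{d(d-1)}{2R}-\frac{d(R-1)}{2R}=\frac{d(d-R)}{2R},$$
and by symmetry at most $d(3s-1)-d(d-R)/(2R)$. As $d/R\geq 5s/6$ we
get
$$|f|\leq d\Big(3s-\frac dR\Big)\leq F:=\frac{13}{6}\,ds
\quad\mbox{and}\quad g\geq-dR-\frac{Fk}{l}.$$
Since $\Delta\neq0$ this implies $|\Delta|\geq p^{-F}2^{-dR-Fk/l}$.
Now use \eqref{eps}.
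\end{proof}

\subsection{The upper bound}

Put $\alpha:=\log 2$ and $c:=0.491$. For $\mu\in\{-1,0,1\}$ let
$\Gamma_\mu$ be the circle of radius $1/10$ around $\mu\alpha$ in the
complex plane.

\begin{lemma}\label{minor}
Let $x_1,\ldots,x_\nu\in[-R/2,R/2]$, let
$\beta_q\in\Gamma_{\mu_q}$ for $1\leq q\leq\nu$, and put
$\rho_q:=\exp\big(\frac R2(|\mu_q|\alpha+\frac1{10})\big)$. Then
$$\big|\det\big(\exp(\beta_qx_r)/\rho_q\big)_{1\leq r,q\leq\nu}\big|
\leq(4\nu)^\nu\Big(\frac{\kappa}{\nu}\Big)^{\nu^2/2},
\quad\mbox{where }\ \kappa:=\frac{cR}{4}\exp\Big(\frac32\Big).$$
\end{lemma}

\begin{proof}
Let $V(x)$ and $V(\beta)$ be the Vandermonde determinants of the $x_r$
and of the $\beta_q$. The formula of Harish-Chandra \cite{HC} and
Itzykson and Zuber \cite{IZ} states that
$$\det\big(\exp(\beta_qx_r)\big)=
\frac{V(x)V(\beta)}{\prod_{i=0}^{\nu-1}i!}
\int\exp\Tr\big(\diag(\beta)\,U\diag(x)\,U^*\big)\,dU,$$
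where $dU$ is the Haar probability measure on the unitary group of
degree $\nu$. Both sides are entire functions of the $\beta_q$, so the
formula holds for complex $\beta_q$. The diagonal entries of
$U\diag(x)U^*$ lie in $[-R/2,R/2]$. Hence the integrand has absolute
value at most $\prod_q\rho_q$.

In a Vandermonde determinant the $i$-th power may be replaced by any
monic polynomial of degree $i$. On $[-R/2,R/2]$ the monic Chebyshev
polynomial of degree $i$ is bounded by $2(R/4)^i$. On the three
circles we have
$$|\beta^3-\alpha^2\beta|\leq
\tfrac1{10}(\alpha+\tfrac1{10})(2\alpha+\tfrac1{10})<c^3,\quad
|\beta|<2c,\quad|\beta^2-\tfrac12\alpha^2|<2c^2 .$$
Multiplying powers of $\beta^3-\alpha^2\beta$ by $1$, $\beta$ or
$\beta^2-\frac12\alpha^2$ gives a monic polynomial of each degree $i$
that is bounded by $2c^i$ on the circles. So Hadamard's inequality and
$cR/4>1$ yield
$$|V(x)V(\beta)|\leq(4\nu)^\nu(cR/4)^{\nu(\nu-1)/2}
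\leq(4\nu)^\nu(cR/4)^{\nu^2/2}.$$

It remains to bound the factorials. For $i\geq1$ convexity and
Stirling's formula give
$$\int_i^{i+1}(\xi\log\xi-\xi)\,d\xi
\leq\Big(i+\frac12\Big)\log i-i+\frac1{2i}\leq\log i!,$$
and for $i=0$ the integral is negative. Summing over $i$ we obtain
$$\log\prod_{i=0}^{\nu-1}i!\geq
\frac{\nu^2}{2}\Big(\log\nu-\frac32\Big).\qedhere$$
\end{proof}

\begin{lemma}\label{upper}
With $H:=h+1.12$ we have
\begin{align*}
\log|\Delta|\leq{}&\tfrac32d(d-1)\log(10l)+dR(\log2+0.15)+N\log(16N)\\
&-NE+\frac{(E+N/2)^2}{2H}.
\end{align*}
\end{lemma}

\begin{proof}
Column operations replace $\binom{lx}{i}$ by $l^ix^i/i!$ without
changing $\Delta$. By \eqref{eps} we have
$y^\mu=\exp(\mu\alpha x)(1+\delta_{x,\mu})$ with
$|\delta_{x,\mu}|\leq\varepsilon$. Cauchy's formula expresses
$x^i\exp(\mu\alpha x)/i!$ as the mean value of
$\exp(\beta x)(\beta-\mu\alpha)^{-i}$ over $\beta\in\Gamma_\mu$. As the
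determinant is linear in each column, there are numbers
$\beta_{i,\mu}\in\Gamma_\mu$ with
$$|\Delta|\leq(10l)^{3d(d-1)/2}\,
\big|\det\big(\exp(\beta_{i,\mu}x)(1+\delta_{x,\mu})\big)\big| .$$
Divide the column $(i,\mu)$ of the last matrix by
$\exp\big(\frac R2(|\mu|\alpha+\frac1{10})\big)$. The product of these
$N$ divisors is $\exp(dR(\log2+0.15))$. The resulting matrix is a sum
$B+B'$, where all minors of $B$ are bounded by Lemma \ref{minor} and
all entries of $B'$ have absolute value at most $\varepsilon$.

Now $\det(B+B')$ is a signed sum of at most $4^N$ products of a minor
of $B$, of some size $0\leq\nu\leq N$, and the complementary minor of
$B'$. The latter is bounded by $(N\varepsilon)^{N-\nu}$. Hence
$$|\det(B+B')|\leq(16N)^N\max_{0\leq\nu\leq N}\exp(-\psi(\nu)),$$
where $\psi(\nu):=\frac{\nu^2}{2}\log\frac\nu\kappa+(N-\nu)E$ and
$\psi(0):=NE$. As $N/R\geq 5s/2$ we have
$$\log\frac N\kappa+1\geq\log\frac{10s}{c}-\frac12>H .$$
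Together with $\log(\nu/N)\geq1-N/\nu$ this gives
$$\psi(\nu)\geq\frac{H\nu^2}{2}-\Big(E+\frac N2\Big)\nu+NE
\geq NE-\frac{(E+N/2)^2}{2H}.\qedhere$$
\end{proof}

\subsection{Comparison of the bounds}

\begin{proof}[Proof of Theorem \ref{powers}]
Put $z:=E/d$ and $\omega:=l/(4s^2)$. Since $t\geq10$ and $s\geq5$,
$$3h\leq z\leq3.3h,\quad1\leq\omega\leq1.44,\quad h>2.995,\quad
h/s<0.6 .$$
Combine Lemmas \ref{lower} and \ref{upper}, substitute
$\log p=E/(0.795\,l)$ and divide by $d^2$. This gives
\begin{align*}
3z-\frac{(z+1.5)^2}{2H}\leq{}&1.5\log(10l)+\frac{1.364\,z}{s\omega}
+\frac{1.537R}{d}\\
&+\frac{3\log(48d)-1.5\log(10l)}{d}.
\end{align*}
We have $R/d\leq0.24$, $d\geq50$ and $l\geq107$. So the last two terms
are at most $0.369$ and $0.258$. Moreover
$1.5\log(10l)<3h+1.375+1.5\log\omega$. Therefore
\begin{equation}\label{compare}
3z-\frac{(z+1.5)^2}{2H}\leq
3h+2.002+1.5\log\omega+\frac{1.364\,z}{s\omega}.
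\end{equation}
The left hand side of \eqref{compare} is concave in $z$ and the right
hand side is affine in $z$. So for a contradiction it suffices to show
that \eqref{compare} fails at $z=3h$ and at $z=3.3h$. We use that
$1.5\log\omega+\gamma/\omega\leq\gamma$ for $1\leq\omega\leq1.44$ and
$\gamma\geq2.16$, and that $H>4.115$.

For $z=3h$ the left hand side equals
$$4.5h+0.54-\frac{1.7298}{H}>4.5h+0.11,$$
and the right hand side is at most $3h+2.002+2.46$. The difference
exceeds $1.5h-4.36>0$.

For $z=3.3h$ the left hand side equals
$$4.455h+1.1484-\frac{2.411208}{H}>4.455h+0.56,$$
and the right hand side is at most $3h+2.002+2.71$. The difference
exceeds $1.455h-4.16>0$.
\end{proof}

\section{Perfect codes of radius 1}\label{final}

We return to the assumptions and the notation of Section
\ref{exponents}. We use the numerical values
\begin{equation}\label{sums}
\sum_{5\leq q\leq103}\frac1q=0.98909\ldots\quad\mbox{and}\quad
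\sum_{7\leq q\leq103}\frac1q=0.78909\ldots,
\end{equation}
where $q$ runs through the primes. Note that distinct exponents have
distinct least prime factors.

\begin{corollary}\label{odd}
All exponents are odd and at most $106$.
\end{corollary}

\begin{proof}
By \eqref{close} and Proposition \ref{short} (b),
$$|2^k-p_i^{l_i}|\leq a<2^{0.197k}\leq2^{(k-1)/5}<p_i^{l_i/5}.$$
As $p_i\geq211$ and $k$ is prime to $l_i$, Theorem \ref{powers} gives
$l_i\leq106$. If $l_i$ is even, then $k$ is odd and $p_i^{l_i}$ is a
square, which contradicts Theorem \ref{known} (b).
\end{proof}

\begin{proposition}\label{three}
No exponent is divisible by $3$.
\end{proposition}

\begin{proof}
Assume that $p_i^{l_i}=y^3$ for some $i$ and some integer $y$. Then $3$
does not divide $k$. Put
$$(u,v):=\begin{cases}
(y,\ 2^{(k-1)/3})&\mbox{if }k\equiv1\pmod3,\\
(2^{(k+1)/3},\ y)&\mbox{if }k\equiv2\pmod3 .
\end{cases}$$
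By \eqref{close} we have $|u^3-2v^3|\leq2a$, $v^3\geq2^{k-1}$ and
$u/v>1.2$ in both cases. So Theorem \ref{known} (c) yields
$$2a\geq|u^3-2v^3|\geq4v^3\,\Big|\frac uv-\sqrt[3]2\Big|
>v^{0.55}\geq2^{11(k-1)/60}.$$
As $K>a/1.45$, this gives $\log K>0.127k-1.2$. Let $x\leq106$ be the
largest exponent. Since $k\geq249$ and $k\geq7.72x$, we obtain
\begin{equation}\label{Klarge}
\log K>\max(30.4,\ 0.98x-1.2).
\end{equation}

On the other hand $K$ divides the least common multiple $L(x)$ of the
odd numbers up to $x$. Adding the logarithms of the odd primes shows
that
$$\log L(x)<0.975x\quad\mbox{for all }x\leq106 .$$
The quotient $\log L(x)/x$ is largest at $x=83$, where
$\log L(83)=80.82\ldots$. For $x\leq31$ this already contradicts
\eqref{Klarge}, so let $x\geq32$. If neither $3$ nor $5$ were an
exponent, then \eqref{sums} would give
$\sigma\leq\frac19+\frac1{25}+0.79<0.99$, contrary to Proposition
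\ref{short} (c). So $3$ or $5$ is an exponent, and as the exponents are
pairwise coprime, $9$ or $25$ does not divide $K$. But $27$ and $25$
divide $L(x)$. Hence $K\leq L(x)/5$ and $\log K<0.975x-1.6$, again
contradicting \eqref{Klarge}.
\end{proof}

We can now prove Delsarte's conjecture for radius $1$.

\begin{theorem}\label{main}
Let $2\leq w\leq n-2$. The Johnson graph $J(n,w)$ has a perfect code of
radius $1$ if and only if $(n,w)=(6,3)$. In this case the perfect codes
are the pairs of complementary triples.
\end{theorem}

\begin{proof}
In $J(6,3)$ there are $20$ vertices and a ball has $10$ elements, so a
perfect code consists of two words at distance $3$, and any two such
words form one.

Assume that some other $J(n,w)$ has a perfect code of radius $1$, where
without loss of generality $w\leq n-w$. By Corollary \ref{odd} and
Proposition \ref{three} the least prime factors of its exponents are
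distinct primes between $5$ and $103$. So $\sigma<0.99$ by
\eqref{sums}. This contradicts Proposition \ref{short} (c).
\end{proof}

\end{document}
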